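\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\gl}{\mathfrak{gl}}\newcommand{\fA}{\mathfrak A}
\newcommand{\cH}{\mathcal H}\newcommand{\cT}{\mathcal T}\newcommand{\cD}{\mathcal D}
\newcommand{\fs}{\mathfrak s}\newcommand{\fd}{\mathfrak d}\newcommand{\bw}{\mathbf w}
\newcommand{\La}{\Lambda}\newcommand{\ph}{\varphi}\newcommand{\sC}{\mathsf C}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\str}{\operatorname{str}}
\newcommand{\adj}{\operatorname{adj}}\newcommand{\sgn}{\operatorname{sgn}}

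\begin{document}
\title[Complexity of XXX spin chains]{On the complexity of the supersymmetric XXX spin chains associated to $\gl_{m|n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homogeneous $\gl_{m|n}$ XXX spin chains, periodic or quasi-periodic, are shown to be solvable in polynomial time. We construct an orthonormal eigenbasis of the transfer matrix labeled by words. Every eigenvalue is computed from its label by a deterministic algorithm whose cost is polynomial in the length of the chain and in the number of digits. A quantum circuit of polynomial size maps the standard basis to the eigenbasis. Consequently the time evolution can be exponentially fast-forwarded. The polynomials do not depend on $m$ and $n$. The proof is based on a semiclassical estimate for the trigonometric KZ equations which requires no spectral gap.
\end{abstract}
\maketitle

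\section{Introduction}
The Bethe ansatz replaces the diagonalization of a spin chain by a system of algebraic equations. For $\gl_{1|1}$ this solves the model in the strongest sense. Lu and Mukhin \cite{LM} identified the eigenvectors with the monic divisors of one explicit polynomial, so any one of the exponentially many eigenvalues can be written down at once.

For general $\gl_{m|n}$ the equations are coupled and nested. Their completeness is known, see \cite{MTV1,MTV2} for the even case and \cite{CLV} for the supersymmetric one. But completeness is a bijection with the solutions of a polynomial system of exponential degree, and it gives no efficient way to reach a single eigenvalue or eigenvector. Free fermion chains are diagonalized by small quantum circuits \cite{VCL}, while the published circuits for Bethe vectors of XXX chains have exponential cost in general \cite{VD,So,RN,HN}. For ground energies of Heisenberg models see \cite{BGLW}. The paper \cite{LPSC} poses the complexity of the Bethe equations as an open question. It also proposes an adiabatic method for excited states, and explains why that method does not apply to Heisenberg chains.

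We settle both problems, for eigenvalues and for eigenvectors, for all $m$ and $n$.

\medskip

Consider the transfer matrix on $(\C^{m|n})^{\otimes N}$ with a unitary diagonal twist. This includes the $SU(m)$ Sutherland chains and the supersymmetric $t$-$J$ model. To each word $\bw$ of length $N$ we attach an eigenvector $\psi_\bw$, and these vectors form an orthonormal basis. The eigenvalue of $\psi_\bw$ is computed to $b$ bits in time polynomial in $N$ and $b$. A circuit of size polynomial in $N$ and $1/\epsilon$ sends the standard basis to this basis, up to phases and an error $\epsilon$ in operator norm, see Theorem \ref{thm main}. There are no exceptional states, and no string hypothesis is used.

It follows that the evolution for time $\mathsf t$ has a circuit of size polynomial in $N$, $1/\epsilon$ and $\log\mathsf t$, see Corollary \ref{cor ff}. This is exponential fast-forwarding in the sense of \cite{AA}.

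\medskip

As in \cite{CLV}, we deform the chain to one with distant inhomogeneities. We have no useful lower bound for the gaps along the deformation, so the adiabatic theorem is not available. Instead we use the trigonometric KZ and qKZ equations with a large parameter $k$. Their asymptotic solutions are known to give Bethe vectors \cite{TV}. We prove that suitable exact solutions differ from the eigenbasis by at most $\mathrm{poly}(N)/k$, see Theorem \ref{thm est}.

These solutions come from the Kazhdan--Lusztig basis of the lowest two-sided cell. A relation between canonical bases and KZ solutions goes back to \cite{FKV}. What we need is that their Gram matrix is exponentially close to the identity both for $k\to+\infty$ and for $k\to-\infty$. A Riemann--Hilbert argument in the variable $k$, in the spirit of Birkhoff \cite{Bi}, then gives an expansion in $1/k$ whose constants are exponential in a power of $N$. Unitarity and Markov's inequality make the constants polynomial.

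\medskip

Section \ref{sec not} contains the notation and the facts about the spectrum that we use. The solutions $\Theta$ are studied in Section \ref{sec theta}. The main theorems are stated in Section \ref{sec main} and proved in Section \ref{sec proof}. Section \ref{sec time} treats the time evolution.

\section{Notation}\label{sec not}
\subsection{Supersymmetric spin chains}
Fix $N\ge2$ and set $\nu=N(N-1)/2$. We write $i=\sqrt{-1}$, and $C$ for absolute constants. Norms of matrices are operator norms.

Let $P_{jl}$ be the graded flips of $(\C^{m|n})^{\otimes N}$. Let $Q=\mathrm{diag}(e^{2\pi i\theta_p})$, where $\theta_p\in[0,1)$ are rational numbers with a common denominator $\fd$. The \emph{transfer matrix} is
\begin{align}\label{eq T}
\cT_Q(x)&=\str_0\big((P_{01}-ix)\cdots(P_{0N}-ix)Q^{(0)}\big)\\
&=(-ix)^N\str Q+\sum_{r\ge1}\ \sum_{j_1<\dots<j_r}(-ix)^{N-r}P_{j_1j_2}\cdots P_{j_1j_r}Q^{(j_1)}.\nonumber
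\end{align}
Fix a weight subspace $V_\mu$. It has an orthonormal basis $v_\bw$ labeled by the words in which the letter $p$ occurs $\mu_p$ times. At most $N$ letters occur. We number them $1,2,\dots$ so that $\theta_p$ is non-decreasing.

\subsection{The KZ equations}
Let $\cH$ be the subspace of the even space $(\C^N)^{\otimes N}$ with orthonormal basis $e_\sigma=e_{\sigma_1}\otimes\dots\otimes e_{\sigma_N}$, $\sigma\in\mathfrak S_N$. We call $\sigma_j$ the \emph{color} of the site $j$. The flips $P_{jl}$ exchange sites, and $\Pi_{ab}$ exchanges the colors $a$ and $b$.

We use the following diagonal operators:
\begin{itemize}
\item $E_a^{(j)}$ is the projector onto the vectors with $\sigma_j=a$;
\item $s_{(a)}=\sum_js_jE_a^{(j)}$ for $s\in\C^N$;
\item $\varepsilon_{ab}$ equals $1$ if $a$ stands to the right of $b$, and $-1$ otherwise;
\item $\fs$ is multiplication by $\sgn\sigma$.
\end{itemize}
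Put $u=(N!)^{-1/2}\sum e_\sigma$ and $u^-=\fs u$.

Let $\fA=\{\ph\in\R^N\mid\ph_1<\dots<\ph_N<\ph_1+2\pi\}$ be the alcove, and $\ph^\circ_a=2\pi a/N$ its center. Put $y_a=e^{i\ph_a}$ and $Y=\mathrm{diag}(y_a)$. The trigonometric KZ system \cite{M,C} is the compatible system
\begin{equation}\label{eq KZ}
\frac{\partial f}{\partial\ph_a}=\cD_af,\qquad
\cD_a(s,c)=is_{(a)}+\frac c2\sum_{b\ne a}\Big(\cot\frac{\ph_a-\ph_b}2+i\varepsilon_{ab}\Big)\Pi_{ab}.
\end{equation}
For real $\ph$ we have $\cD_a(s,c)^\dagger=-\cD_a(\bar s,-\bar c)$. Hence the scalar product of a solution at $(\bar s,-\bar c)$ with a solution at $(s,c)$ is constant. Also $\fs\cD_a(s,c)\fs=\cD_a(s,-c)$.

For $s=-icz$ write $\cD_a=cH_a(\ph,z)$. The \emph{dynamical Hamiltonians} $H_a$ commute, and they are Hermitian for real $\ph,z$. In the region $\im\ph_1\ll\dots\ll\im\ph_N$ the operator $\cD_a$ tends to $i\xi_a$, where
\[
\xi_a(s,c)=s_{(a)}+\frac c2\sum_{b\neq a}\big(\varepsilon_{ab}-\sgn(a-b)\big)\Pi_{ab}.
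\]
The $\xi_a$ commute and are triangular with diagonal $s_{(a)}$. They satisfy the relations of the graded Hecke algebra, in particular $\Pi_{a,a+1}\xi_a-\xi_{a+1}\Pi_{a,a+1}=c$. Symmetric polynomials in the $\xi_a$ act as scalars.

\subsection{Intertwiners}\label{sec int}
Set $\check R_j(x)=(c-xP_{j,j+1})/(c-x)$ and $\mathcal Ce_\sigma=y_{\sigma_1}e_{(\sigma_2,\dots,\sigma_N,\sigma_1)}$. The following lemma is due to Cherednik, see \cite{O2}.

\begin{lem}\label{lem int}
The operator $\check R_j(s_j-s_{j+1})$ maps solutions at $s$ to solutions at the point $s'$ obtained by exchanging $s_j$ and $s_{j+1}$. The operator $\mathcal C$ maps solutions at $s$ to solutions at $(s_2,\dots,s_N,s_1+1)$.
\end{lem}
\begin{proof}
Let $x=s_j-s_{j+1}$, $\chi=E_a^{(j+1)}-E_a^{(j)}$ and $P=P_{j,j+1}$. Then $\cD_a(s)=\cD_a(s')-ix\chi$ and $P\cD_a(s)=\cD_a(s')P-ic\chi$, which gives the first statement. The second one follows from $(\cot\frac{\ph_a-\ph_b}2-i)\,y_a/y_b=\cot\frac{\ph_a-\ph_b}2+i$.
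\end{proof}

Thus $K_1=\check R_1(s_2-s_1-1)\cdots\check R_{N-1}(s_N-s_1-1)\mathcal C$ increases $s_1$ by one. Conjugating it by the $\check R_l$ we get the qKZ operator $K_j$, which increases $s_j$ by one. Let $\gamma_j=2j-N-1$, and let $K$ be a product of the $K_j^{\pm1}$ which takes $s$ to $s+\gamma$. It consists of at most $CN^3$ factors $\check R_l$ and $\mathcal C^{\pm1}$. They are unitary for real $s,\ph$ and imaginary $c$.

For $s=-icz$ and $c\to\infty$ these operators have limits $K_j^0$, $K^0$, which commute with the $H_a$. At $z=0$ we have $K_j^0=\mathcal C$, so $K^0=1$.

Let $\cT(x)=\tr_0\big((P_{01}+i(z_1-x))\cdots(P_{0N}+i(z_N-x))Y^{(0)}\big)$, acting on $\cH$. Then
\begin{equation}\label{eq TK}
\cT(z_1)=\prod_{l>1}(1+i(z_l-z_1))\,K^0_1.
\end{equation}
By the Yang--Baxter equation the $\check R_j$ permute the $z_j$ in $\cT(x)$. Hence every $\cT(z_j)$ commutes with the $H_a$. The leading coefficient of $\cT(x)$ is a scalar, so $\cT(x)$ commutes with the $H_a$ for all $x$.

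\subsection{The spectrum}
Write $x^{\rm top}=x_1^{N-1}x_2^{N-2}\cdots x_{N-1}$.

\begin{lem}\label{lem cyc}
The functional $p\mapsto\langle u,p(\xi)u^-\rangle$ is antisymmetric, and
\[
\langle u,\xi^{\rm top}u^-\rangle=\pm\frac1{N!}\prod_{j<l}(c+s_j-s_l).
\]
For real $\ph,z$ the vectors $u$, $u^-$ are cyclic for the $H_a$, and the joint spectrum of the $H_a$ is simple.
\end{lem}
\begin{proof}
If $p$ is symmetric in the variables $a,a+1$, then $p(\xi)$ commutes with $\Pi_{a,a+1}$ and the functional vanishes. This gives antisymmetry. The value on $\xi^{\rm top}$ is a homogeneous polynomial of degree $\nu$ in $(s,c)$. The operator $\check R_j(x)$ fixes $u$ and multiplies $u^-$ by $(c+x)/(c-x)$. So by Lemma \ref{lem int} the quotient of this polynomial by $\prod(c+s_j-s_l)$ is symmetric in $s$. It is therefore a constant, which is computed at $c=0$.

The difference $H_a-\xi_a(z,i)$ is a combination of the $\Pi_{ab}$. By the Hecke relations, the span of $p(H)u^-$ with $\deg p\le j$ equals the span of $p(\xi)u^-$ with $\deg p\le j$. The associated graded space is a quotient of the coinvariant algebra of $\mathfrak S_N$. The socle survives in it, since the functional kills the degrees below $\nu$ and $\prod(i+z_j-z_l)\ne0$. Hence the dimension is $N!$ and $u^-$ is cyclic. For $u$ use $\fs H_a(z)\fs=-H_a(-z)$. Commuting Hermitian operators with a cyclic vector have simple joint spectrum.
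\end{proof}

The first two statements of the next lemma are a form of the quantum-classical duality, cf.\ \cite{GZZ,MTV1}. For $h\in\C^N$ let $L$ be the $N\times N$ matrix with $L_{aa}=h_a$ and $L_{ab}=-iy_b/(y_a-y_b)$.

\begin{lem}\label{lem lax}
Let $\ph,z$ be real and $W(x)=\prod(x-z_j)$. The joint eigenvalues $h$ of the $H_a$ are the solutions of
\begin{equation}\label{eq lax}
\det(x-L)=W(x).
\end{equation}
The corresponding eigenvalue of $\cT(x)$ is $(-i)^NW(x)\tr Y+(-i)^{N-1}\tr(Y\adj(x-L))$. The Jacobian in $h$ of the $N$ equations \eqref{eq lax} has modulus at least $1/N!$ at every solution.
\end{lem}
\begin{proof}
By continuity assume that the $z_j$ are distinct. Let $\psi$ be a unit eigenvector and $o_a=\langle u,E_a^{(1)}\psi\rangle$. Let $\mathbf 1=(1,\dots,1)^T$. Then $\mathbf 1^To=\langle u,\psi\rangle\ne0$. Applying $\langle u,E_a^{(1)}\,\cdot\,\rangle$ to $H_a\psi=h_a\psi$ gives $Lo=z_1o$. The $\check R_j$ permute the $z_j$, so \eqref{eq lax} holds. The top degree parts of these equations are the elementary symmetric functions of $h$. Hence there are $N!$ solutions with multiplicity, and we have found all of them.

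The eigenvalue of $K^0_1$ is $\kappa_1=y^To/\mathbf 1^To$. Write $\adj(z_1-L)=o\,\ell^T$, and note that $YLY^{-1}=L+i-i\mathbf 1\mathbf 1^T$. Since $\ell^T(YL-LY)o=0$, we get $\tr(Y\adj(z_1-L))=\kappa_1\,\mathbf 1^T\adj(z_1-L)\mathbf 1$. Taking the characteristic polynomial of $YLY^{-1}$ at $z_1+i$ we get $i\mathbf 1^T\adj(z_1-L)\mathbf 1=W(z_1+i)$. With \eqref{eq TK} this proves the formula at $x=z_1$. By symmetry it holds at every $z_j$, hence for all $x$.

Consider the functionals $\sum_hp(h)/\mathrm{Jac}(h)$ and $\langle u,p(H)u^-\rangle$ on the algebra of functions on the solutions. Both vanish for $\deg p<\nu$, by the Euler--Jacobi formula and by the proof of Lemma \ref{lem cyc}. This is a subspace of codimension one, so they are proportional. Their values at $h^{\rm top}$ are $\pm1$ and $\pm\prod(i+z_j-z_l)/N!$. Therefore
\[
|\mathrm{Jac}(h)|^{-1}=\frac{N!\,|\langle u,\psi\rangle\langle\psi,u^-\rangle|}{\prod_{j<l}|i+z_j-z_l|}\le N!.\qedhere
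\]
\end{proof}

From now on $z=t\gamma$. The eigenlines depend analytically on $(\ph,t)\in\fA\times\R$. We label them by $\sigma$ so that the line $\sigma$ tends to $\C e_\sigma$ as $t\to+\infty$. Let $h_\sigma$ and $\kappa_\sigma$ be the eigenvalues of $(H_a)$ and $K^0$ on this line.

\section{Solutions $\Theta$}\label{sec theta}
\subsection{Definition of $\Theta$}
Let $\sum s_j=0$, $\re c>-N^{-2}$ and $\Delta=\prod_{a<b}2\sin\frac{\ph_b-\ph_a}2$. We recall three facts from \cite{M,HS,O1,O2}.
\begin{enumerate}
\item[(A1)] There is a unique solution $F(s,c)$ of \eqref{eq KZ} such that $\Delta^{-c}F$ is holomorphic at $\ph=0$ with value $u$. It is holomorphic in $(s,c)$. The function $\Delta^{-c}\langle u,F\rangle$ is the Heckman--Opdam function of type $A_{N-1}$ with spectral parameter $s$ and multiplicity $c$.
\item[(A2)] For generic $s$ and $\im\ph_1\ll\dots\ll\im\ph_N$, the function $\langle u,F\rangle$ is a sum of series with leading terms $e^{i\pi\nu c/2}\,\mathbf c(ws)e^{i\langle ws,\ph\rangle}$, $w\in\mathfrak S_N$, where
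\[
\mathbf c(s)=\prod_{j=1}^N\frac{\Gamma(jc)}{\Gamma(c)}\prod_{j<l}\frac{\Gamma(s_j-s_l)}{\Gamma(s_j-s_l+c)}.
\]
\item[(A3)] There is a differential operator, polynomial in $c$ and invariant under the extended affine Weyl group, which takes $\langle u,F(s,c)\rangle$ to $\eta\,\langle u,F(s,c+2)\rangle$. Here $\eta$ is the product of the forms $c+s_j-s_l$ and $c+1+s_j-s_l$, $j\ne l$, divided by a polynomial in $c$. This is the raising shift operator applied twice.
\end{enumerate}

The extended affine Hecke algebra with parameter $v=e^{-i\pi c}$ acts on the solutions by monodromy \cite{C,HS}. Near a wall $x=0$ of $\fA$, a solution is generically a sum of two parts with exponents $x^{c}$ and $x^{-c}$. The generator $T_j$ is the half-turn $x\mapsto e^{-i\pi}x$ followed by the reflection, and it acts on these parts by $v$ and $-v^{-1}$. The rotations of $\fA$ act by substitution. For real $s$ and imaginary $c$ the $T_j$ are self-adjoint and the rotations are unitary.

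The Bernstein element $X^\lambda$ is the continuation along $\ph\mapsto\ph+2\pi\lambda$ in the region of (A2). Thus the center acts by evaluation at $X=e^{2\pi is}$. We have $T_jF=vF$ for $1\le j<N$.

Let $\sC_w$ be the Kazhdan--Lusztig basis, normalized by $\sC_{r_j}=T_j+v^{-1}$ for the simple reflections $r_j$. Its coefficients and structure constants are non-negative. Hence the coefficients of $\sC_w$ sum to at most $2^{\ell(w)}$ at $v=1$. Let $w_0$ be the longest element of $\mathfrak S_N$. Then $\sC_{w_0}F=[N]!\,F$, where $[N]!=\prod_{j\le N}(v^j-v^{-j})/(v-v^{-1})$.

The lowest two-sided cell has $a$-function $\nu$, and its based ring is the algebra of $N!\times N!$ matrices over the representation ring of $SL_N$, see \cite{L2,X1} and \cite[Section 1.4]{X2}. The rows are labeled by $N!$ elements $d$ with $\ell(dw_0)=\ell(d)+\nu\le N^3$. Together with \cite{L1} this gives
\begin{equation}\label{eq cell}
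\sC_{w_0d^{-1}}\sC_{d'w_0}=\sum_\lambda h^\lambda_{dd'}(v)\,\chi_\lambda(X)\,\sC_{w_0},\qquad
h^\lambda_{dd'}\in\delta_{dd'}\delta_{\lambda0}\,v^\nu+v^{\nu-1}\Z[v^{-1}].
\end{equation}
Here $\chi_\lambda$ are the irreducible characters of $SL_N$, and the $h^\lambda_{dd'}$ are invariant under $v\mapsto v^{-1}$.

Write $\sC_{dw_0}=\mathsf P_d\sC_{w_0}$, where $\mathsf P_d$ is a combination of the $T_w$ with $w$ minimal in $w\mathfrak S_N$. We define $\Theta(s,c)$ to be the square matrix with columns $\mathsf P_dF(s,c)$.

\subsection{Properties of $\Theta$}
Set $\delta=1/(2N^2)$ and
\[
g(s,c)=\frac{(2\pi)^\nu}{N!}\prod_{j=1}^N\frac{\Gamma(1+jc)^2}{\Gamma(1+c)^2}\ \prod_{j<l}\frac1{\Gamma(1+c+s_j-s_l)\,\Gamma(c-s_j+s_l)}.
\]
\begin{prop}\label{prop theta}
The matrix $\Theta$ has the following properties.
\begin{enumerate}
\item[(i)] $\Theta(s+\gamma,c)=K\Theta(s,c)$ and $\Theta(s',c)=\check R_j(s_j-s_{j+1})\Theta(s,c)$.
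\item[(ii)] For $|\re c|\le\delta$ the matrix $G=\Theta(\bar s,-\bar c)^\dagger\Theta(s,c)$ satisfies
\[
\|G-1\|\le\exp\big(CN^3(1+|\im s|)-\pi|\im c|\big).
\]
\item[(iii)] $\Theta(\bar s,\bar c)^\dagger\,\fs\,\Theta(s,c)=g(s,c)B$, where $B$ is a constant unitary matrix.
\end{enumerate}
\end{prop}

Now put $s=-ict\gamma$ and write $\Theta(c)=\Theta(c;\ph,t)$. Let $d(\ph)$ be the least distance from the differences $\ph_a-\ph_b$ to $2\pi\Z$. \emph{The letter $\La$ denotes a quantity bounded by a polynomial, with absolute coefficients, in $N$, $|t|$ and $\log(4/d(\ph))$.} It may increase from line to line.

Call a complex point $(\ph',t')$ \emph{close} to a real point $(\ph,t)$ if $|t'-t|\le1/(4N)$, $|\ph'-\ph|\le1$, and each $\ph_a-\ph_b$ changes by at most half of its distance to $2\pi\Z$. For $\re c\le0$, $c\neq0$, define
\[
\widetilde\Theta(c)=\big(\Theta(-\bar c;\bar\ph,\bar t)^\dagger\big)^{-1}.
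\]
Let $\Gamma$ be the line $\re c=-\delta$, oriented upwards. On $\Gamma$ put $J=\Theta-\widetilde\Theta=\widetilde\Theta\,(G-1)$.

\begin{lem}\label{lem bound}
At real and at close points, for $\re c\ge0$ we have
\[
\|\Theta(c)\|\le e^{\La(1+|c|)},\qquad\|\Theta(c)^{-1}\|\le|c|^{-\nu}e^{\La(1+|c|)}.
\]
\end{lem}

\begin{lem}\label{lem jump}
At real points $\|J(c)\|\le e^{\La-2|c|}$ on $\Gamma$. If $(\ph,t)$ depends holomorphically on $x$ in the unit disc, is real for real $x$, and stays close to its value at $x=0$, then the same bound holds for $|x|\le1/\La$.
\end{lem}

\subsection{Proofs of properties}
\begin{proof}[Proof of Proposition \ref{prop theta}]
The operators $K$ and $\check R_j$ are holomorphic and periodic in $\ph$, and equivariant under permutations of colors. So they commute with the monodromy. At $\ph=0$ they fix $u$, so by (A1) they map $F$ to $F$. This proves (i).

We have $\langle F(\bar s,-\bar c),F(s,c)\rangle=1$, as one sees by letting $\ph\to0$. By \eqref{eq cell} and the adjointness properties, $G_{dd'}=\sum_\lambda h^\lambda_{dd'}\chi_\lambda(X)/[N]!$. In the numerator of $G_{dd'}-\delta_{dd'}$ the terms $v^{\pm\nu}$ cancel. Applying the trivial character to \eqref{eq cell} at $v=1$ gives $\sum_\lambda h^\lambda_{dd'}(1)\chi_\lambda(1)\le4^{N^3}$. The weights $\lambda$ which occur have size at most $CN^3$. Finally, $|[N]!|\ge2^{-N}e^{\pi\nu|\im c|}$ in the strip. This proves (ii).

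Let $f'=\fs F(\bar s,\bar c)$, a solution at $(\bar s,-\bar c)$. Conjugation by $\fs$ changes the generators of the Hecke algebra only by signs. Hence the entries of the left side of (iii) are $\Z[v^{\pm1}]$-combinations of the numbers $b_\lambda=\langle f',X^\lambda F\rangle$.

Take $s$ generic. In the region of (A2), the vector $F$ and the covector $f'^\dagger$ are sums of series with leading terms $e^{i\langle ws,\ph\rangle}r_w$ and $e^{-i\langle ws,\ph\rangle}l_w$. Here $r_w$ and $l_w$ are right and left eigenvectors of the $\xi_a$ with eigenvalue $ws$. Thus $b_\lambda=\sum_we^{2\pi i\langle ws,\lambda\rangle}l_w(r_w)$. By (A2),
\[
\langle u,r_w\rangle\,l_w(u^-)=v^{-\nu}\mathbf c(s)\mathbf c(-s).
\]
The ratio $\langle u,r_w\rangle l_w(u^-)/l_w(r_w)$ is the matrix element, between $u$ and $u^-$, of a spectral projector of the $\xi_a$. By Lemma \ref{lem cyc} it equals $\pm\sgn(w)\prod_{j<l}(c+s_j-s_l)\big/\big(N!\prod_{j<l}(s_j-s_l)\big)$.

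Now the reflection formula for $\Gamma$ shows that $b_\lambda$ is $v^{-\nu}g$ times the quotient of the alternant of $X^\lambda$ by the Weyl denominator, up to a fixed fourth root of unity. So, up to this root, the entries of $B$ are symmetric Laurent polynomials in $X$ with coefficients in $\Z[v^{\pm1}]$.

For real $s$ and $c=ik$ we have
\[
|g|=\prod_{j<l}2|\sin\pi(s_j-s_l+ik)|\ \prod_{j=1}^N\frac{\sinh\pi k}{\sinh\pi jk}\longrightarrow1\qquad(k\to\pm\infty).
\]
By (ii), $B^\dagger B\to1$ both for $v\to0$ and for $v\to\infty$. Hence $B$ does not depend on $v$, and it is unitary for $X$ in the compact torus. By Parseval's identity and integrality, each row has one non-zero entry, which is a monomial in $X$. A symmetric monomial on the torus of $SL_N$ is constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem bound}]
Along the ray $r\ph^\circ$, $0<r\le1$, the vector $\Delta^{-c}F$ solves a linear equation with matrix $-\frac cr\sum_{a<b}(1-\Pi_{ab})+O(N^C(|s|+|c|))$. The first term does not increase norms if $\re c\ge0$. So $\|F(\ph^\circ)\|\le\exp(N^C(1+|s|+|c|))$.

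Each $T_j$ is a continuation along a short path at distance at least $1/N$ from the walls, so it obeys the same bound. Therefore so does $\mathsf P_d$. The transport from $\ph^\circ$ to $\ph$ along the segment, and then to a close point, has norm at most $e^{\La(1+|c|)}$. This gives the first estimate.

By Proposition \ref{prop theta}(iii) it remains to bound $1/g$. The numbers $1\pm it(\gamma_j-\gamma_l)$ have real part at least $1/2$. Hence their products with $c$ make an angle at least $1/\La$ with the negative axis, and Stirling's formula applies. The terms $c\log c$ cancel, because $2\sum_j(j-1)=2\nu$. At $c=0$ the function $1/g$ has a pole of order $\nu$. Thus $|1/g|\le|c|^{-\nu}e^{\La(1+|c|)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem jump}]
At a real point $\widetilde\Theta^\dagger\widetilde\Theta=G^{-1}$ on the imaginary axis, so $\|\widetilde\Theta\|\le2$ there for $|c|\ge CN^3$. With Lemma \ref{lem bound} we see that $(c/(1-c))^\nu\widetilde\Theta$ is bounded by $e^\La$ on the whole axis, and has exponential type at most $\La$ in the left half-plane. By the Phragm\'en--Lindel\"of theorem $\|\widetilde\Theta\|\le e^\La$ on $\Gamma$. Now Proposition \ref{prop theta}(ii) gives $\|J\|\le e^{\La-\pi|c|}$.

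At close points $\|J\|\le e^{\La(1+|c|)}$. Apply the two-constants theorem: a function bounded by $M_1$ in the unit disc and by $M_0\le M_1$ on the real diameter is bounded by $M_0(M_1/M_0)^{C|x|}$ for $|x|\le1/2$.
\end{proof}

\section{Main theorems}\label{sec main}
\subsection{Main theorem for the KZ equations}
\begin{thm}\label{thm est}
There is a constant unitary matrix $A$ with the following property. For every $(\ph,t)\in\fA\times\R$ there are a real diagonal matrix $S=\mathrm{diag}(S_\sigma)$ and a unitary matrix $\Psi$, whose column $\psi_\sigma$ spans the eigenline $\sigma$, such that
\[
\big\|\Theta(ik;\ph,t)A-\Psi e^{ikS}\big\|\le\La/k\qquad\text{for all }k\ge\La.
\]
\end{thm}
Note that the matrices have size $N!$, while $\La$ is polynomial in $N$.

\subsection{Main theorem for the spin chains}
Circuits are built from one- and two-qubit gates, and may use auxiliary qubits which start and end in the zero state.

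\begin{thm}\label{thm main}
The space $V_\mu$ has an orthonormal basis $\psi_\bw$, labeled by the words of weight $\mu$, such that $\cT_Q(x)\psi_\bw=\mathcal E_\bw(x)\psi_\bw$ and the following hold.
\begin{enumerate}
\item[(i)] A deterministic algorithm computes the coefficients of $\mathcal E_\bw(x)-(-ix)^N\str Q$ within $2^{-b}$ in time polynomial in $N$, $b$ and $\log\fd$.
\item[(ii)] For every $\epsilon\in(0,1)$ one can construct, in time polynomial in $N$, $1/\epsilon$ and $\log\fd$, a quantum circuit $U$ which is within $\epsilon$, in operator norm on $V_\mu$, of a unitary operator of the form $v_\bw\mapsto e^{i\alpha_\bw}\psi_\bw$.
\end{enumerate}
The polynomials do not depend on $m$, $n$, $\mu$ or $\bw$.
\end{thm}

\begin{rem}
For $Q=1$ the coefficients in \eqref{eq T} generate a maximal commutative subalgebra of $\C[\mathfrak S_N]$, see \cite{MTV1}. So the $\psi_\bw$ are then eigenvectors of the higher transfer matrices as well. The degrees of our polynomials are large, and we have not tried to reduce them.
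\end{rem}

\section{Proof of main theorems}\label{sec proof}
\subsection{The integral representation}
We use two classical theorems.
\begin{enumerate}
\item[(C)] Let $f$ be holomorphic and of exponential type in $\re c\ge0$, and bounded on the imaginary axis. If $\limsup c^{-1}\log|f(c)|\le a$ along one arithmetic progression of positive numbers, then $e^{-ac}f(c)$ is bounded in the half-plane. This is Cartwright's theorem combined with the Phragm\'en--Lindel\"of theorem, see \cite[Chapter 10]{Bo}.
\item[(P)] Let invertible matrices $M_j$ converge to an invertible matrix. Then the Lyapunov exponents of $M_j\cdots M_1$, with multiplicities, are the logarithms of the moduli of the eigenvalues of the limit. In particular, their sum is the growth rate of the determinant. This is Perron's theorem.
\end{enumerate}

\begin{prop}\label{prop rep}
There are a constant unitary matrix $A$ and real analytic functions $S_\sigma:\fA\times\R\to\R$ such that for $\re c>-\delta$,
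\begin{equation}\label{eq rep}
\Theta(c)Ae^{-cS}=\Psi+\frac1{2\pi i}\int_\Gamma\frac{J(c')Ae^{-c'S}}{c-c'}\,dc'.
\end{equation}
Here $\Psi$ is unitary and its column $\psi_\sigma$ spans the eigenline $\sigma$. Moreover,
\begin{equation}\label{eq dS}
dS_\sigma=\sum_ah_{\sigma,a}\,d\ph_a-i\log\kappa_\sigma\,dt,
\end{equation}
where $\log\kappa_\sigma=0$ at $t=0$.
\end{prop}
\begin{proof}
Constants in this proof may depend on $N$ in any way. In Steps 1--4 we take $t=i\tau$ with $\tau>0$ small and rational, and $\ph$ real and near $\ph^\circ$. Then $s=c\tau\gamma$.

\emph{Step 1. Boundedness on the axis.} The vector $-\gamma$ is the reversal of $\gamma$. By Proposition \ref{prop theta}(i), $\Theta(c;\ph,\bar t)=\mathcal R\,\Theta(c;\ph,t)$, where $\mathcal R$ is a product of operators $\check R_j$. It does not depend on $c$, and $\mathcal R=1+O(\tau)$. On the imaginary axis $G=(\mathcal R\Theta)^\dagger\Theta$, and $G\to1$ exponentially because $\tau$ is small. Hence $\Theta$ is bounded on the axis, and so is $\Theta^{-1}$ away from $c=0$. By Lemma \ref{lem bound} and the Phragm\'en--Lindel\"of theorem, the same holds in every strip $0\le\re c\le\mathrm{const}$.

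\emph{Step 2. A difference equation.} The operator in (A3) commutes with the monodromy, and $v$ is unchanged by $c\mapsto c+2$. Therefore (A3) holds with $F$ replaced by any column of $\Theta$.

By Lemma \ref{lem cyc} there are $N!$ monomials $H^\beta$ such that the covectors $\langle u,H^\beta\,\cdot\,\rangle$ form a basis for small $\tau$. For a solution $f$ we have $\partial^\beta\langle u,f\rangle=\langle u,(c^{|\beta|}H^\beta+\text{lower powers of }c)f\rangle$. So $f$ is recovered from these derivatives by a matrix which is rational in $c$. This remains true if $s$ is shifted by a constant vector.

Choose an even $q>0$ with $q\tau\in\Z$. Combining (A3) with Proposition \ref{prop theta}(i), we find that $M(c)=\Theta(c+q)\Theta(c)^{-1}$ is rational in $c$. By Step 1, both $M$ and $M^{-1}$ are bounded as $c\to i\infty$. Hence $M(c)$ has an invertible limit at infinity.

\emph{Step 3. The Riemann--Hilbert problem.} For a constant vector $\mathbf a$, call $\limsup_{c\to+\infty}c^{-1}\log\|\Theta(c)\mathbf a\|$ its exponent. By (C) it can be computed along any arithmetic progression. The exponents take values $S_1<\dots<S_p$ and define a flag $V_1\subset\dots\subset V_p$. Let $\pi_j$ be the orthogonal projector onto $V_j\ominus V_{j-1}$. Put $\mathsf S=\sum S_j\pi_j$ and $\Phi(c)=\Theta(c)e^{-c\mathsf S}$.

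By (C), $\Phi$ is bounded for $\re c\ge0$. By Step 2 and (P), $\det\Theta$ has growth rate $\tr\mathsf S$ along $q\Z_{>0}$. Applying (C) to $(c/(1+c))^{\nu N!}/\det\Theta$, we see that $\Phi^{-1}$ is bounded as well, away from $c=0$. Consequently
\[
\widetilde\Theta(c)e^{-c\mathsf S}=\big((\mathcal R\,\Phi(-\bar c))^\dagger\big)^{-1}
\]
is bounded for $\re c\le0$, away from $c=0$. Since $\Theta=\widetilde\Theta G$ in the strip, $\Phi$ is bounded for $\re c\ge-\delta$.

We have two bounded functions on the two sides of $\Gamma$. Their jump $Je^{-c\mathsf S}$ decays exponentially by Lemma \ref{lem jump}. By Liouville's theorem,
\begin{equation}\label{eq cauchy}
\Phi(c)=\Phi_0+\frac1{2\pi i}\int_\Gamma\frac{J(c')e^{-c'\mathsf S}}{c-c'}\,dc',\qquad
\Phi_0=\Theta(0)+\frac1{2\pi i}\int_\Gamma J(c')e^{-c'\mathsf S}\,\frac{dc'}{c'}.
\end{equation}
The second formula is the first one at $c=0$. The matrix $\Phi_0=\Phi(+\infty)$ is invertible.

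\emph{Step 4. Dependence on parameters.} A change of $\ph$, or a rational change of $\tau$, of size $\eta'$ multiplies $\Theta(c)$ on the left by a matrix which, like its inverse, has norm $e^{O(\eta'c)}$. This holds for $c$ in a suitable progression, by \eqref{eq KZ} and Proposition \ref{prop theta}(i). So the exponent of $\mathbf a$ is Lipschitz in $(\ph,\tau)$, uniformly in $\mathbf a$.

Choose a point at which $p$ is maximal. Near it the flag and the $\pi_j$ are constant, and the $S_j$ are Lipschitz. By \eqref{eq cauchy}, $\Phi_0$ is Lipschitz and $\Phi(c)\to\Phi_0$ uniformly as $c\to+\infty$.

For $x\in\R^N$ we have $\Theta(c;\ph+x/c)=(e^{\sum x_aH_a}+o(1))\Theta(c;\ph)$. Therefore
\[
e^{c(S_j(\ph+x/c)-S_j(\ph))}\,\Phi_0\pi_j\longrightarrow e^{\sum x_aH_a}\,\Phi_0\pi_j.
\]
So the range of $\Phi_0\pi_j$ lies in a joint eigenspace of the $H_a$, and $\partial S_j/\partial\ph_a$ is the eigenvalue. The spectrum is simple for small $\tau$. Hence the $\pi_j$ have rank one and correspond to the eigenlines $\sigma$. Let the columns of $A$ be unit vectors in their ranges.

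In the same way, $\Theta(c;\tau+1/c)=(K^0+o(1))\Theta(c;\tau)$ for integers $c\to+\infty$. This gives $c(S_\sigma(\tau+1/c)-S_\sigma(\tau))\to\log\kappa_\sigma$ uniformly. Thus \eqref{eq dS} holds on an open set of real $(\ph,\tau)$. By continuity \eqref{eq cauchy} holds on all of this set.

\emph{Step 5. Continuation.} The functions $h_\sigma$ and $\log\kappa_\sigma$ are holomorphic in a simply connected complex neighborhood of $\fA\times\R$. As $\tau$ is small, we may assume that it contains our open set and the segments joining it to $t=0$. By \eqref{eq dS}, $S_\sigma$ extends holomorphically to this neighborhood. It is real on the segments. It is then real on $\fA\times\R$, because there $h_\sigma$ is real and $|\kappa_\sigma|=1$.

By Lemma \ref{lem jump}, applied to one variable at a time, the integrals in \eqref{eq cauchy} are holomorphic in $(\ph,t)$ near these sets. So \eqref{eq cauchy} and the eigenvector equations for $\Psi=\Phi_0A$ continue to $\fA\times\R$. Finally, $\Psi$ is unitary there because $G\to1$ as $c\to i\infty$.
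\end{proof}

\subsection{The estimate}
\begin{proof}[Proof of Theorem \ref{thm est}]
By \eqref{eq rep} and Lemma \ref{lem bound} we have $\|S\|\le\La$. So the numerator in \eqref{eq rep} has norm at most $e^{\La-2|c'|}$. Expand $1/(c-c')$ in powers of $c'/c$, and note that $|ik-c'|\ge\delta$. For all $D$ and $k>0$ we get
\begin{equation}\label{eq exp}
\Big\|\Theta(ik)Ae^{-ikS}-\Psi-\sum_{j=1}^D\frac{\Psi_j}{(ik)^j}\Big\|\le\frac{e^\La D!}{k^D},\qquad\|\Psi_j\|\le e^\La j!,
\end{equation}
where $\Psi_j=\frac1{2\pi i}\int_\Gamma J(c')Ae^{-c'S}c'^{\,j-1}dc'$.

Let $D$ be the least integer exceeding both this $\La$ and $CN^3$. For $k\ge3D$ the remainder is at most $(eD/k)^D\le3D/k$, and $\|\Theta(ik)\|\le2$ by Proposition \ref{prop theta}(ii). Hence the polynomial $\Psi+\sum_{j\le D}\Psi_j(x/i)^j$ has norm at most $3$ on $[0,1/(3D)]$.

By Markov's inequality, applied to matrix elements between unit vectors, differentiation increases the supremum on this interval by a factor at most $6D^3$. So the polynomial differs from $\Psi$ by at most $18D^3/k$ at $x=1/k$. This proves the theorem. We also obtain
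\begin{equation}\label{eq coef}
\|\Psi_j\|\le3(6D^3)^j\quad(j\le D),\qquad\|\Psi_j\|\le e^jj!\quad(j>D).\qedhere
\end{equation}
\end{proof}

\subsection{The path}
Split the colors $1,\dots,N$ into consecutive blocks $B_1,B_2,\dots$ of sizes $\mu_1,\mu_2,\dots$. For $a\in B_p$ put $\ph^Q_a=2\pi\theta_p$ and $\ph^B_a=2\pi p/N$. Let
\[
\ph(r)=(1-r)\ph^Q+r(1-r)\ph^B+r^2\ph^\circ,\qquad0<r\le1.
\]
The three points lie in the closure of $\fA$, so $d(\ph(r))\ge2\pi r^2/N$. Our path has two parts. On the first part $\ph=\ph^\circ$ and $t$ decreases from a large value to $0$. On the second part $t=0$ and $r$ decreases from $1$ to a small value. We use the parameters $x=t$ and $x=\log r$, respectively.

The derivative of $\ph_a-\ph_b$ in $\log r$ is at most $CN$ times the distance from $\ph_a-\ph_b$ to $2\pi\Z$. Hence on both parts a disc of radius $1/(CN^2)$ in $x$ consists of close points. On the second part \eqref{eq KZ} reads $df/dx=c\,\Omega(r)f$, where $\Omega(r)=\sum_ar\ph_a'(r)H_a$. We have
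\begin{equation}\label{eq Omega}
\|\Omega(r)\|\le CN^3,\qquad\Big\|\Omega(r)-\sum_{a<b}m_{ab}\Pi_{ab}\Big\|\le CN^3\fd\,r.
\end{equation}
Here $m_{ab}=2$ if $a,b$ are in the same block, $m_{ab}=1$ if they are in different blocks with equal twists, and $m_{ab}=0$ otherwise. The operator $\sum m_{ab}\Pi_{ab}$ is a sum of commuting class sums of transpositions, so it has integer eigenvalues.

\begin{lem}\label{lem start}
For $t\ge CN^4$ the matrix $\Psi(\ph^\circ,t)$ is within $CN^4/t$ of a diagonal unitary matrix. The function $h_\sigma/t$ is holomorphic and bounded by $N$ for $|1/t|\le1/(CN^4)$.
\end{lem}
\begin{proof}
We have $\|H_a-t\gamma_{(a)}\|\le CN^2$. So the spectral projector $\hat E_a^{(j)}$ of $H_a$ for the eigenvalues near $t\gamma_j$ is within $CN^2/|t|$ of $E_a^{(j)}$. It is holomorphic in $1/t$, and the products $\prod_j\hat E^{(j)}_{\sigma_j}$ have rank one by continuity. This gives the second statement.

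For real $t$ the maps $\mathcal P_a(Z)=\sum_j\hat E_a^{(j)}ZE_a^{(j)}$ are contractions, and $\|\mathcal P_a(1)-1\|\le CN^3/t$. Hence $\mathcal P_1\cdots\mathcal P_N(1)$ is within $CN^4/t$ of the identity. This matrix maps $e_\sigma$ to a multiple of $\psi_\sigma$.
\end{proof}

\begin{lem}\label{lem end}
There is a unitary matrix $\Psi^0$ such that for $r=2^{-j}$ the matrix $\Psi(\ph(r),0)$ is within $\La\sqrt{\fd r}$ of $\Psi^0$ times a diagonal unitary matrix. The columns $\psi^0_\sigma$ of $\Psi^0$ are eigenvectors of $\cT(x)$ at $\ph=\ph^Q$, $z=0$.
\end{lem}
\begin{proof}
Take $k$ of order $(\fd r)^{-1/2}$ with $k\log2\in2\pi\Z$. By \eqref{eq Omega}, the transport from $r$ to $r/2$ at $c=ik$ is within $CN^3k\fd r$ of the identity. By Theorem \ref{thm est}, the matrices $\Psi$ at $r$ and $r/2$ agree up to a diagonal unitary factor and an error $\La\sqrt{\fd r}$. If $k<\La$, this bound is trivial. The errors are summable over $r=2^{-j}$. The last statement follows by passing to the limit.
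\end{proof}

Call a color odd if its block corresponds to an odd letter. Let $\sgn'\sigma$ be the sign of the sequence of odd colors in $\sigma$. Define an isometry $\iota:V_\mu\to\cH$ by
\[
\iota(v_\bw)=\Big(\prod_p\mu_p!\Big)^{-1/2}\sum_{\sigma:\ \sigma_j\in B_{\bw_j}}\sgn'(\sigma)\,e_\sigma.
\]
It takes graded flips to flips, and $Q^{(j)}$ to $Y^{(j)}$ at $\ph=\ph^Q$. By \eqref{eq T} it intertwines $\cT_Q(x)$ and $\cT(x)$ up to the scalar term $(-ix)^N(\str Q-\tr Y)$. Put $\Omega_p=\sum_{a<b,\ a,b\in B_p}\Pi_{ab}$. The image of $\iota$ is the subspace on which $\Omega_p=\binom{\mu_p}2$ for even $p$, and $\Omega_p=-\binom{\mu_p}2$ for odd $p$, where parity refers to the letter.

Let $\sigma(\bw)$ be the permutation in the above sum in which the colors of each even block increase from left to right, and those of each odd block decrease.

\begin{lem}\label{lem label}
The vector $\psi^0_{\sigma(\bw)}$ lies in the image of $\iota$.
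\end{lem}
\begin{proof}
Constants in this proof may depend on $N$. Let $\sigma=\sigma(\bw)$. Consider points $\ph=\ph'+\varrho\ph^\circ$, where $\ph'$ is constant on blocks and its values on different blocks are at distance at least $\varrho'$ modulo $2\pi$. Let $a_p$ be the first color of $B_p$, and $Z_p=\sum_{a\in B_p}(\ph^\circ_a-\ph^\circ_{a_p})\gamma_{(a)}$. Then
\begin{equation}\label{eq block}
\sum_{a\in B_p}(\ph_a-\ph_{a_p})H_a=t\varrho Z_p+\Omega_p+O(\varrho/\varrho').
\end{equation}
Let $\lambda$ be the eigenvalue of the left side on $\psi_\sigma$. It is continuous, and it is near an integer while $t\varrho$ and $\varrho/\varrho'$ are small. On our path $\varrho=r^2$ and $\varrho'\ge r/C$ for small $r$, with $C$ depending on $N$. So $\psi^0_\sigma$ is an eigenvector of $\Omega_p$. Its eigenvalue is the integer nearest to $\lambda$ at $\ph'=\ph^B$, at any fixed $t=t_1$, and at small $\varrho$.

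Take $t_1$ large and let $t\ge t_1$. Then $K_j^0=Y^{(j)}+O(1/t)$. By continuity from $t=\infty$, the eigenvalue of $K^0_j$ on $\psi_\sigma$ stays near $y_{\sigma_j}$. Hence $\psi_\sigma$ is near the span $\cH_\bw$ of the $e_{\sigma'}$ with $\sigma'_j\in B_{\bw_j}$ for all $j$. The operator $t\varrho Z_p+\Omega_p$ preserves $\cH_\bw$. By \eqref{eq block}, $\lambda$ is within $O(\varrho)$ of its spectrum on $\cH_\bw$.

On $\cH_\bw$ this operator acts in one tensor factor $\C[\mathfrak S_{\mu_p}]$. There its largest eigenvalue is simple, by the Perron--Frobenius theorem. The gap below it is bounded away from zero uniformly in $t\varrho\ge0$, since the gap grows as $t\varrho\to\infty$.

Let the letter $p$ be even. By the rearrangement inequality, $\lambda$ follows the largest eigenvalue as $t\to\infty$. So it does so for all $t\ge t_1$. At $t=t_1$ that eigenvalue is near $\binom{\mu_p}2$. For an odd letter, conjugate by $\fs$ and use the smallest eigenvalue.
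\end{proof}

We define $\psi_\bw=\iota^\dagger\psi^0_{\sigma(\bw)}$. These are orthonormal eigenvectors of $\cT_Q(x)$, and their number is $\dim V_\mu$.

\subsection{The circuit}
\begin{proof}[Proof of Theorem \ref{thm main}(ii)]
Choose $t_1$ of order $N^4/\epsilon$. Choose $r=2^{-j}$ with $\La\sqrt{\fd r}\le\epsilon$, so that $\log(1/r)$ is polynomially bounded. Then choose $k\ge\La/\epsilon$ of polynomial size with $kt_1\in\Z$.

At $c=ik$ we have $s=kt\gamma$. By Proposition \ref{prop theta}(i), $\Theta(ik;\ph^\circ,t_1)=\mathcal K\,\Theta(ik;\ph^\circ,0)$, where $\mathcal K$ is a product of $kt_1$ operators $K$. Let $\mathcal U$ be the unitary transport along the second part of the path. Then
\[
\mathcal U\mathcal K^{-1}\,\Theta(ik;\ph^\circ,t_1)=\Theta(ik;\ph(r),0).
\]
Apply Theorem \ref{thm est} at both ends, and then Lemmas \ref{lem start} and \ref{lem end}. We find that $\mathcal U\mathcal K^{-1}$ is within $C\epsilon$ of $\Psi^0$ times a diagonal unitary matrix. Let $U$ be the composition of the map $v_\bw\mapsto e_{\sigma(\bw)}$, the operator $\mathcal U\mathcal K^{-1}$, and $\iota^\dagger$. By Lemma \ref{lem label} it has the required form, after rescaling $\epsilon$.

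It remains to count gates. The first map is a reversible classical computation. The isometry $\iota$ prepares a signed uniform superposition of permutations in each block, which takes polynomially many gates. The operator $\mathcal K$ is a product of at most $CN^3kt_1$ two-site gates and cyclic shifts with phases.

Finally, $\mathcal U$ is the evolution for time $\log(1/r)$ under the Hamiltonian $k\Omega$. This Hamiltonian is a sum of $\nu$ Hermitian terms, each with one explicitly computable entry per row. The terms and their derivatives in $x$ are polynomially bounded. So the first order product formula gives a circuit of polynomial size.
\end{proof}

\subsection{The eigenvalues}
\begin{lem}\label{lem disc}
At every point $x_0$ of the path, $h_\sigma$ extends holomorphically to the disc $|x-x_0|\le1/\La$ and is bounded there by $e^\La$.
\end{lem}
\begin{proof}
Let $\mathbf a$ be the column $\sigma$ of $A$, and put
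\[
\rho(\zeta,x)=\Theta(0)\mathbf a+\frac1{2\pi i}\int_\Gamma J(c')\,\mathbf a\,e^{-c'\zeta}\,\frac{dc'}{c'}.
\]
By Lemma \ref{lem jump}, $\rho$ is holomorphic and bounded by $e^\La$ for $|\zeta-S_\sigma(x_0)|\le1$ and $|x-x_0|\le1/\La$. For real $x$ we have $\psi_\sigma=\rho(S_\sigma,x)$ by \eqref{eq cauchy}. The $j$-th derivative of $\rho$ in $\zeta$ at this point is the column $\sigma$ of $(-1)^j\Psi_j$. So \eqref{eq coef} gives $\|\rho\|\le C$ for real $x$ and $|\zeta-S_\sigma(x)|\le1/\La$.

We have $|S_\sigma'|\le\La$. On the second part of the path this follows from \eqref{eq Omega}. On the first part $S'_\sigma(0)=0$ and $|S_\sigma''|\le\|dK^0/dt\|$. By the two-constants theorem in $x$, the bound $\|\rho\|\le C$ therefore holds in a complex polydisc of radius $1/\La$ around $(S_\sigma(x_0),x_0)$. By Cauchy's estimates, $\rho$ is as near to $\psi=\psi_\sigma(x_0)$ as we need in a smaller polydisc of the same kind.

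By \eqref{eq dS}, $S_\sigma$ solves the equation
\[
S'=-i\log\frac{\langle\psi,K^0\rho(S,x)\rangle}{\langle\psi,\rho(S,x)\rangle}\qquad\text{or}\qquad
S'=\frac{\langle\psi,\Omega\,\rho(S,x)\rangle}{\langle\psi,\rho(S,x)\rangle}
\]
on the first or the second part of the path. The right side is holomorphic and bounded by $\La$ in the polydisc. Hence $S_\sigma$ extends to a disc of radius $1/\La$. The required extension of $h_{\sigma,a}$ is $\langle\psi,H_a\rho\rangle/\langle\psi,\rho\rangle$ at $\zeta=S_\sigma(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}(i)]
We follow the solution $h=h_{\sigma(\bw)}$ of \eqref{eq lax} along the path, from $t=CN^4$ to a value $r=2^{-j}$ chosen below. The equations are evaluated by determinants of size $N$. Near the solution, their first and second derivatives are bounded by $e^\La$. By Lemma \ref{lem lax}, so is the inverse of the Jacobi matrix. Thus Newton's iteration converges quadratically to $h$ from any point within $e^{-\La}$ of it.

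Suppose that $h(x_0)$ is known to sufficiently many bits. Implicit differentiation gives its Taylor coefficients up to order $D$, with a loss of a number of bits polynomial in $\La$ and $D$. By Lemma \ref{lem disc}, the Taylor polynomial approximates $h$ at distance $1/(2\La)$ from $x_0$ within $e^\La2^{-D}$. For a polynomially large $D$ this is enough to start Newton's iteration, which restores the precision. The number of steps is polynomial in $N$ and $\log(1/r)$.

The first step is made in the variables $h/t$ and $1/t$, using Lemma \ref{lem start}. It starts at $1/t=0$, where $h/t$ is the permutation of $\gamma$ given by $\sigma(\bw)$ and the Jacobian is $\pm\prod_{j<l}(\gamma_j-\gamma_l)$.

At the end of the path, Lemma \ref{lem lax} gives the eigenvalue of $\cT(x)$. By Lemma \ref{lem end}, its coefficients below the leading one differ from those of $\mathcal E_\bw(x)$ by at most $2^N\La\sqrt{\fd r}$. This is less than $2^{-b-1}$ for some $r$ with $\log(1/r)$ polynomial in $N$, $b$ and $\log\fd$.
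\end{proof}

\section{Time evolution}\label{sec time}
The Hamiltonian of the chain is $\mathbf H=i\,\cT_Q(0)^{-1}\cT_Q'(0)$. For $Q=1$ it equals $P_{12}+P_{23}+\dots+P_{N1}$. In general the last term is conjugated by the twist.

\begin{cor}\label{cor ff}
For every real $\mathsf t$, the operator $e^{-i\mathsf t\mathbf H}$ on $V_\mu$ is approximated within $\epsilon$ by a circuit which is constructed in time polynomial in $N$, $1/\epsilon$, $\log\fd$ and $\log(2+|\mathsf t|)$.
\end{cor}
\begin{proof}
The energy of $\psi_\bw$ is $i\mathcal E_\bw'(0)/\mathcal E_\bw(0)$, and $|\mathcal E_\bw(0)|=1$. Apply $U^{-1}$. Compute the energy of the word reversibly within $\epsilon/(2+|\mathsf t|)$, by Theorem \ref{thm main}(i). Multiply by the corresponding phase, undo the computation, and apply $U$. The phases $e^{i\alpha_\bw}$ cancel, and the total error is at most $C\epsilon$.
\end{proof}

\end{document}
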